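\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{examp}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\tg}{\widetilde{\g}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\ch}{ch}
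\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The equivariant character of the isospectral commuting variety\\
and Hilbert series of commuting schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every complex reductive group $G$, with Weyl group $W$, we determine the
bigraded $G\times W$-character of the normalized isospectral commuting variety.
We also give closed formulas for the Hilbert series of the commuting scheme in
every simple type except $E_8$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected complex reductive group with Lie algebra $\g$, Cartan
subalgebra $\ft$ of dimension $r$, Weyl group $W$ and positive roots $R_+$. Our
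character formulas come from relating three families of objects attached to $G$.

The first family is built from the commuting scheme $\fC\subset\g\times\g$. Its
central member is the coordinate ring $\RR$ of the normalized isospectral
commuting variety, studied by Ginzburg \cite{Gi}. This is a bigraded
$G\times W$-module. For $w\in W$, let $\chi_w\in R(G)[[q,t]]$ be the trace of $w$
on $\RR$, and put
\[
\zeta_\al=\frac{1-qte^\al}{(1-qe^\al)(1-te^\al)(1-e^{-\al})},\qquad
\Sigma(f)=\frac1{(1-q)^r(1-t)^r}\sum_{v\in W}v\Big(f\prod_{\al\in R_+}\zeta_\al\Big).
\]
Bellamy and Ginzburg proved that $\chi_1=\Sigma(1)$, see \cite[\S2.4]{BG}. This
formula forgets the action of $W$, so it does not give the Hilbert series of the
commuting variety. They compute the $W$-action for $G=GL_n$, on those isotypic
components whose highest weight has at most one positive entry \cite[\S5.3]{BG}.

The second family consists of the cohomology groups of regular semisimple
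Hessenberg varieties, with Tymoczko's action of $W$ \cite{Ty}. Hodge theory links
them to $\RR$, through the support theorem of Precup and Sommers \cite{PS}.

The third family consists of the complexes obtained from commuting schemes of
Levi subgroups by parabolic induction, as in the Hall algebra construction of
Schiffmann and Vasserot \cite{SV}.

The closest later results are the following. Garbali and Zinn-Justin \cite{GZ}
computed the character of $\C[\fC]$ for $\mathfrak{gl}_n$, assuming $\fC$ to be
Cohen--Macaulay. Sempliner and Yang \cite{SY} have since proved that $\fC$ is
normal and Cohen--Macaulay for every $\g$. Goyal \cite{Go} found the singly graded
Hilbert series in type $G_2$ with the help of Gr\"obner bases, and a formula for
the degree of $\fC$ in small rank. We know of no earlier formula in general type,
either for the traces $\chi_w$ with $w\ne1$ or for the Hilbert series of $\fC$.

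\medskip
Here is a summary of the sections.
\medskip

Section \ref{s:ind} introduces the induction functors. Theorem \ref{t:koszul}
identifies all the Koszul homology of the equations $[x,y]=0$ with isotypic
components of $\RR$. Its degree zero part, $\C[\fC]=\RR^W$, gives a short proof of
the characteristic zero Lie algebra case of \cite{SY}.

Section \ref{s:hess} contains the main result, Theorem \ref{t:main}. To each
Hessenberg space $H$ we attach an explicit linear equation in the traces $\chi_w$.
The equation for a Borel subalgebra is the formula of Bellamy and Ginzburg. We
then show that the whole system has a unique solution. This determines the
multiplicity in $\RR$ of every irreducible $G\times W$-module, in every bidegree
and for every $G$.

Section \ref{s:min} proves a recursion for $\C[\fC]$ along a minuscule weight,
Theorem \ref{t:min}. It yields a closed formula for the Hilbert series in types
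$A,B,C,D,E_6,E_7$. For example, the character of $\C[\fC]$ for
$\mathfrak{sp}_{2n}$ is
\[
\Sigma\Big(\prod_{k=1}^n\frac{z_k}{z_k+z_k^{-1}+\dots+z_n+z_n^{-1}}\Big).
\]
For $GL_n$ it yields a closed formula for the entire $G\times W$-character.

Section \ref{s:small} treats rank at most four by interpolation, and so gives
closed formulas in types $G_2$ and $F_4$.

One limitation should be stated. Theorem \ref{t:main} is not a closed formula. It
involves the inverse of a matrix whose entries are computed from the root system
by finite linear algebra. In type $E_8$ it is the only expression we have for the
Hilbert series of $\fC$.

\section{Parabolic induction and Koszul homology}\label{s:ind}

\subsection{Notation}
The spaces we study depend only on $\g$, so we assume that the derived group of
$G$ is simply connected. Choose $T\subset B\subset G$ so that $R_+$ is the set of
weights of $\g/\fb$. Let $S$ be the set of simple roots, $N=|R_+|$ and
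$\fn=[\fb,\fb]$. Put $\fT=\ft\times\ft$, and let $\fT^\circ$ be the set of pairs
on which no root vanishes identically. The scheme $\fC$ is irreducible of
codimension $2N$ in $\g\times\g$ \cite{Ri}, and $\fC^\circ=G\cdot\fT^\circ$ is
open in it. The map $\fX^\circ=G/T\times\fT^\circ\to\fC^\circ$ is a Galois
covering with group $W$. The isospectral commuting variety is the closure of
$\fX^\circ$ in $\fC\times\fT$, and $\RR$ is the coordinate ring of its
normalization. We call a $\C[\fC]$-module \emph{torsion free} if it embeds in its
sections over $\fC^\circ$.

For $(x,y)\in\g\times\g$, linear functions of $x$ have degree $q$ and those of $y$
have degree $t$. We write $\ch$ for the bigraded character, with alternating signs
in the case of a complex. Characters are viewed as rational functions on
$T\times\C^\times\times\C^\times$. Put
\[
\Delta(u)=(1-u)^r\prod_{\al\in R_+}(1-ue^\al)(1-ue^{-\al}),
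\]
so that $\ch\C[\g\times\g]=1/\Delta(q)\Delta(t)$. Determinants of elements of $W$
are taken on $\ft$.

\subsection{Induction}
For an algebraic group $Q$ with Lie algebra $\fq$, let
$K_Q=\C[\fq\times\fq]\otimes\wedge\fq^*$ be the Koszul DG algebra of the commutator
map. Here $\fq^*$ has cohomological degree $-1$ and bidegree $qt$. Let $P\supset B$
be a parabolic subgroup with Levi quotient $M$. Then $K_P$ is semifree over $K_M$.
For an $M$-equivariant DG module $F$ over $K_M$ and a $P$-module $U$, define
\[
\Eis_P(F;U)=R\Ind_P^G\big((K_P\otimes_{K_M}F)\otimes U\big).
\]
This is an object of the derived category of equivariant $K_G$-modules, and it is
exact in $F$ and $U$. We omit $U$ when it is trivial. The fixed point formula on
$G/P$ gives
\begin{equation}\label{e:cheis}
\ch\Eis_P(F;U)=\sum_{v\in W/W_M}v\Big(\ch F\cdot\ch U
\prod_{\al\in R_+\setminus R_M}\zeta_\al\Big),
\end{equation}
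where $R_M$ is the root system of $M$. If $P\subset P'$, then
$K_P=K_{P'}\otimes_{K_{M'}}K_{P\cap M'}$. By the projection formula, induction is
therefore transitive: for a $P'$-module $U$,
\begin{equation}\label{e:trans}
\Eis_P(F;U)\simeq\Eis_{P'}\big(\Eis_{P\cap M'}(F);U\big).
\end{equation}

For a weight $\mu$, put $\EE(\mu)=\Eis_B(\C[\fT];\C_\mu)$. It is the cohomology on
$G/B$ of the complex $\C[\fb\times\fb]\otimes\wedge\fn^*\otimes\C_\mu$. The
following result is from \cite{Gi}; see also \cite[\S\S2.1--2.2]{BG}.

\begin{thm}[Ginzburg]\label{t:gi}
The complex $\EE(0)$ has cohomology in degree zero only. This cohomology equals
$\RR$, as a subring of $\C[\fX^\circ]$, and it is Cohen--Macaulay.
\end{thm}

Write $\RR_M$ for the ring $\RR$ of the group $M$. By \eqref{e:trans},
$\Eis_P(\RR_M)=\RR$. The two actions of $W_M$ on this ring agree on $\fX^\circ$, so
they agree. Hence
\begin{equation}\label{e:inv}
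\Eis_P(\RR_M^{W_M})=\RR^{W_M}.
\end{equation}

\subsection{Koszul homology}
The splitting in the next proof is a Lie algebra analogue of the appearance of the
structure sheaf as a summand of the coherent Springer sheaf; compare
\cite{BCHN,LNY}.

\begin{thm}\label{t:koszul}
For every $i$, we have $H^{-i}(K_G)\simeq(\RR\otimes\wedge^i\ft^*)^W$, where
$\ft^*$ has bidegree $qt$. In particular, $\C[\fC]=\RR^W$.
\end{thm}

\begin{proof}
Consider the proper map of quasi-smooth derived schemes
\[
\pi:\ G\times_B\Spec K_B\longrightarrow\Spec K_G .
\]
We have $\pi_*\OO=\Eis_B(K_T)$. Filter $K_T=\C[\fT]\otimes\wedge\ft^*$ by the powers
of $\ft^*$. Theorem \ref{t:gi} then gives
$H^{-i}(\pi_*\OO)=\RR\otimes\wedge^i\ft^*$. Over $\fC^\circ$, the map $\pi$ is the
\'etale Galois covering
\[
G\times_T(\Spec K_T)^\circ\to G\times_{N(T)}(\Spec K_T)^\circ .
\]
Indeed, the Koszul complex of $(\al(x),\al(y))$ is acyclic on $\fT^\circ$ for each
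root $\al$.

The source and target of $\pi$ both have virtual dimension $\dim\g$, and both have
equivariantly trivial canonical bundle. For the source, this bundle is induced
from
\[
\det\fn\otimes(\det\fb^*)^{2}\otimes(\det\fb^*)^{-1},
\]
and the bidegrees $q^{\dim\fb}t^{\dim\fb}$ and $(qt)^{\dim\fb}$ cancel. The target
is treated in the same way. Thus $\pi^!\OO\simeq\OO$, and Grothendieck duality
gives an equivariant $K_G$-linear map $\tau:\pi_*\OO\to\OO$ of bidegree zero.

Over $\fC^\circ$, the map $\tau$ is the usual trace, preceded by multiplication by
an invariant unit $c$ of bidegree zero on $\fX^\circ$. The complement of
$\fT^\circ$ in $\fT$ has codimension two, so $c$ is a nonzero constant. The element
$\tau(1)\in\C[\fC]$ has bidegree zero, so it is also a constant, necessarily
$c|W|$. Therefore the unit $K_G\to\pi_*\OO$ is split.

It follows that $H^{-i}(K_G)$ is a direct summand of $\RR\otimes\wedge^i\ft^*$.
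Over $\fC^\circ$ it coincides with the summand of $W$-invariants. Two summands of a
torsion free module that coincide over $\fC^\circ$ are equal.
\end{proof}

\section{Bigraded $G\times W$-character of $\RR$}\label{s:hess}

\subsection{Hessenberg spaces}
A \emph{Hessenberg space} is a $B$-stable subspace $H\subset\g$ containing $\fb$.
Let $R_H\subset R_+$ be the set of weights of $H/\fb$, and put $d=|R_H|$. Let
$\mu_H:\tg_H=G\times_BH\to\g$ be the action map. Over the regular semisimple locus
$\g^{rs}$, it is smooth and projective of relative dimension $d$, and its fibres
have affine pavings \cite{DPS}. The monodromy on the cohomology of a fibre factors
through $W$, and it equals Tymoczko's dot action \cite[\S1]{BC}. Write $A_H^i$ for
the $W$-module $H^{2i}$ of a fibre, and put
\[
D_H(w;u)=\sum_iu^i\tr(w,A_H^i)\in\mathbb Z[u].
\]

These polynomials have an elementary description. Consider the graded module of
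tuples $(f_v)_{v\in W}$ of polynomials on $\ft$ such that $v\al$ divides
$f_v-f_{vs_\al}$ for all $\al\in R_H$. Let $W$ act by $(wf)_v=w(f_{w^{-1}v})$. This
module is the equivariant cohomology of a fibre, and the graded trace of $w$ on it
is $D_H(w;u)/\det(1-uw)$.

We use the following theorem of Precup and Sommers \cite[Theorem 1.1 and \S5]{PS}:
\emph{every simple summand of $R\mu_{H*}\C$ has support $\g$.}

Define
\[
F_H=(1-t)^r\,\Sigma\Big(\prod_{\al\in R_H}\frac{1-te^\al}{1-q^{-1}e^\al}\Big).
\]
Let $\mathbf F$ be the column vector $(F_H)$. Let $\mathbf D$ be the matrix
$(D_H(w;qt))$, with rows indexed by Hessenberg spaces and columns by conjugacy
classes $[w]$.

\begin{thm}\label{t:main}
Let $G$ be any connected complex reductive group.
\begin{enumerate}
\item For every Hessenberg space $H$,
\begin{equation}\label{e:main}
\frac1{|W|}\sum_{w\in W}D_H(w;qt)\,\det(w-t)\,\chi_w=F_H .
\end{equation}
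\item The characters $D_H(\,\cdot\,;1)$ span the space of class functions on $W$.
Hence $\mathbf D^\top\mathbf D$ is invertible, and for every $w\in W$,
\[
\chi_w=\frac{|Z_W(w)|}{\det(w-t)}\,
\big((\mathbf D^\top\mathbf D)^{-1}\mathbf D^\top\mathbf F\big)_{[w]}.
\]
\end{enumerate}
\end{thm}

For $H=\fb$, the character $D_H$ is that of the regular representation, and
\eqref{e:main} reads $\chi_1=\Sigma(1)$. By Theorem \ref{t:koszul}, averaging part
(2) over $W$ gives $\ch\C[\fC]$ in every type. The proof of Theorem \ref{t:main}
occupies the next three subsections.

\subsection{Proof of part (1)}\label{ss:hodge}
We use right $D$-modules, and place the canonical sheaf $\omega_X$ of a smooth
variety in filtration degree zero. For a $G\times\C^\times$-equivariant Hodge module
$\NN$ on $X$, let $\Xi(\NN)$ be the character of $R\Gamma(X,\gr\DR\NN)$. We record
the dilation weight by $q$ and the filtration degree by $qt$. Thus a constant
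vector field on $\g$ has degree $t$. Projective direct images are strict and
commute with $\gr\DR$ \cite[2.3.7, 5.3.1]{Sa1}. So, for $f$ projective,
\begin{equation}\label{e:push}
\Xi(\NN)=\sum_j(-1)^j\,\Xi(\mathcal H^jf_+\NN).
\end{equation}
We compute $\Xi(\omega_{\tg_H})$ in two ways.

If $n=\dim X$, then $\gr\DR\omega_X=\bigoplus_k\Omega_X^{n-k}[k]$, with the $k$th
summand in filtration degree $k$. The cotangent weights of $\tg_H$ at the base
point are $e^{-\al}$ for $\al\in R_+$, and $qe^\beta$ for $\beta$ a weight of $H^*$.
The weights of $H^*$ are $0$ (taken $r$ times), $R_+$ and $-R_H$. The fixed point
formula gives
\begin{equation}\label{e:way1}
\Xi(\omega_{\tg_H})=\sum_{v\in W}v\Big(\prod_{\al\in R_+}
\frac{e^{-\al}-qt}{1-e^{-\al}}\prod_\beta\frac{qe^\beta-qt}{1-qe^\beta}\Big)
=(-1)^dq^{N+r}\Delta(t)\,F_H .
\end{equation}

Now let $\tg=\tg_\fb$ and $\mu=\mu_\fb$. The map $\mu$ is small, so $\mu_+\omega$ is
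the minimal extension of its restriction to $\g^{rs}$. In particular $W$ acts on it
by deck transformations. By the theorem of Precup and Sommers, each
$\mathcal H^j\mu_{H+}\omega$ is also a minimal extension from $\g^{rs}$. It vanishes
unless $j=2i-d$ for some $i$. In that case it extends the variation with fibre
$A^i_H$, which has Hodge type $(i,i)$. Therefore
\[
\mathcal H^{2i-d}\mu_{H+}\omega\simeq(\mu_+\omega\otimes A_H^i)^W,
\]
with the filtration raised by $d-i$. This isomorphism is equivariant, because
$G\times\C^\times$ is connected. Poincar\'e duality and the self-duality of
$W$-modules give $A_H^i\simeq A_H^{d-i}$. Write $\Xi_w$ for the trace of $w$ on
$R\Gamma(\g,\gr\DR\mu_+\omega)$. Then \eqref{e:push} becomes
\begin{equation}\label{e:way2}
\Xi(\omega_{\tg_H})=\frac{(-1)^d}{|W|}\sum_{w\in W}D_H(w;qt)\,\Xi_w .
\end{equation}

It remains to find $\Xi_w$. Factor $\mu$ through the map $\tg\to\g\times\ft$, and
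let $\MM$ be the direct image of $\omega_{\tg}$ on $\g\times\ft$. This is the
Harish-Chandra module. The sheaf $\omega_{\tg}$ is generated by a $G$-invariant
volume form $\eta$ of degree $q^{N+r}$, and $\gr\MM=\RR\cdot\eta$ by
\cite[Theorem 1.3.3]{Gi}. The pull-back of the volume form of $\g$ is
$W$-invariant, and it is a constant multiple of $\big(\prod_{\al\in R_+}\al\big)\eta$.
So $W$ acts on $\eta$ by the sign character. Finally, $\gr\DR\MM$ is the Koszul
complex $\gr\MM\otimes\wedge(\g\oplus\ft)$. Consequently
\[
\Xi_w=q^{N+r}\sgn(w)\det(1-tw)\,\Delta(t)\,\chi_w=q^{N+r}\Delta(t)\det(w-t)\,\chi_w .
\]
Comparing \eqref{e:way1} and \eqref{e:way2} proves \eqref{e:main}.\qed

\subsection{Graded Lie algebras}
Part (2) rests on a lemma that belongs to Lusztig's theory \cite{Lu}; compare also
\cite{EM}. We prove the form that we need, following his method.

Let $h\in\ft$ be rational. Let $\g_k$ be the $k$-eigenspace of $\operatorname{ad}h$,
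and let $G_0$ be the centralizer of $h$. Then $G_0$ has finitely many orbits on
$\g_2$. The rational Grothendieck group of $G_0$-equivariant constructible
complexes on $\g_2$ has a basis $[x,\phi]$. Here $x$ runs over representatives of
the orbits, $\phi$ over the irreducible representations of $\pi_0Z_{G_0}(x)$, and
$[x,\phi]$ is the extension by zero of the corresponding local system.

For a Borel subalgebra $\fb'\supset\ft$, let $I_{\fb'}$ be the direct image of the
constant sheaf under
\[
G_0\times_{B'\cap G_0}(\fb'\cap\g_2)\to\g_2 .
\]
Let $\BB_x$ be the Springer fibre of $x$, and let $\BB_x^h\subset\BB_x$ consist of
the Borel subalgebras that contain $h$. The fibres of the above maps over $x$ are
open and closed pieces of $\BB^h_x$, and they cover it. Call $[x,\phi]$
\emph{relevant} if $\phi$ occurs in $H^*(\BB_x^h)$.

The variety $\BB_x$ has no odd cohomology \cite{DLP}. By the localization theorem,
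neither does the fixed locus of a torus acting on it. Passing to the fixed locus of
a torus also preserves the Euler characteristic, viewed as a virtual character of
any group that commutes with the torus. So this operation does not change the
multiplicity of $\phi$.

\begin{lem}\label{l:graded}
The classes of the complexes $I_{\fb'}$ span the same subspace as the relevant
classes $[x,\phi]$.
\end{lem}

\begin{proof}
Let $\mathsf K$ be the span of the classes $[I_{\fb'}]$. Every direct summand of
$I_{\fb'}$ has its class in the span of the relevant classes. We show, by induction
on $\dim G$, that every relevant $[x,\phi]$ lies in $\mathsf K$. If $h$ is central,
then $\g_2=0$ and this is clear. So assume that $h$ is not central.

Complete $x$ to an $\mathfrak{sl}_2$-triple $(x,h_x,f)$ with $h_x\in\g_0$ and
$f\in\g_{-2}$; take the zero triple if $x=0$. After conjugating, we may assume that
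$h_x\in\ft$. The element $\nu=h_x-h$ commutes with the triple.

\emph{Case 1: $\nu$ is not central.} Let $M$ be the centralizer of $\nu$. Let $Q$
be the parabolic subgroup whose Lie algebra $\fq$ is the sum of the nonnegative
eigenspaces of $\nu$. Put $Q_0=Q\cap G_0$ and $M_0=M\cap G_0$. Then $Q_0$ is the
intersection of $G_0$ with the Jacobson--Morozov parabolic subgroup of $x$. Hence
$Z_{G_0}(x)\subset Q_0$, and $Z_{G_0}(x)$ has the same component group as
$Z_{M_0}(x)$. By $\mathfrak{sl}_2$-theory, $Q_0x$ is the preimage of $M_0x$ under
$\fq\cap\g_2\to\mathfrak m_2$.

Consider pull-back to $\fq\cap\g_2$, followed by direct image along
$G_0\times_{Q_0}(\fq\cap\g_2)\to\g_2$. By the preceding paragraph, this functor
sends the class $[x,\phi]$ for $M$ to the class $[x,\phi]$ for $G$. It sends each
complex $I_{\fb''}$ for $M$ to a complex $I_{\fb'}$ for $G$. The fixed locus of
$\nu$ on $\BB_x^h$ is a disjoint union of copies of the analogous variety for $M$.
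So $[x,\phi]$ is relevant for $M$, and induction gives $[x,\phi]\in\mathsf K$.

\emph{Case 2: $\nu$ is central.} Then $x$ and $f$ lie in the open orbits of $\g_2$
and $\g_{-2}$. Note that Case 1 covers all the other orbits, both for $h$ and for
$-h$. By the decomposition theorem, a shift of the intersection complex
$IC(x,\phi)$ is a summand of some $I_{\fb'}$. In particular, $\fb'$ contains a
$G_0$-conjugate $x'$ of $x$. Up to shift, the Fourier transform of $I_{\fb'}$ is the
analogous complex $I^-_{\fb'}$ on $\g_{-2}$.

We claim that $I^-_{\fb'}$ is supported off the open orbit. Otherwise $\fb'$ also
contains a $G_0$-conjugate $f'$ of $f$. Each of $x'$ and $f'$ belongs to a triple
with semisimple element $h_x$, since $G_0$ fixes $h_x$. A $\fb'$-eigenvector in a
finite dimensional $G$-module is killed by both $x'$ and $f'$. Its $h_x$-weight is
therefore both nonnegative and nonpositive. This forces $h_x=0$, so $h$ is central,
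a contradiction.

By Case 1, the class of the Fourier transform of $IC(x,\phi)$ now lies in the span
of the classes $[I^-_{\fb'}]$. Hence $[IC(x,\phi)]\in\mathsf K$. This class differs
from $\pm[x,\phi]$ by relevant classes on smaller orbits, and those lie in
$\mathsf K$.
\end{proof}

\subsection{Proof of part (2)}
Let $H^\perp\subset\fn$ be the annihilator of $H$ under an invariant form. Let $J_H$
be the direct image of the constant sheaf under $G\times_BH^\perp\to\g$. Up to
shift, $J_H$ is the Fourier transform of $R\mu_{H*}\C$. As we saw in
\S\ref{ss:hodge}, the class of $R\mu_{H*}\C$ in the Grothendieck group is, up to
sign, a linear function of $D_H(\,\cdot\,;1)$. So it suffices to show that the
classes $[J_H]$ span a space of dimension at least $|\operatorname{Irr}W|$.

Let $e$ be nilpotent, and take $h$ from an $\mathfrak{sl}_2$-triple for $e$. We may
assume that $h\in\ft$ and $\g_{>0}\subset\fb\subset\g_{\ge0}$. Each $I_{\fb'}$ arises
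from a Borel subalgebra with $\fb'\cap\g_0=\fb\cap\g_0$. For such $\fb'$, the space
$(\fb'\cap\g_2)\oplus\g_{\ge3}$ is $B$-stable, so it equals $H^\perp$ for some $H$.
The complex $J_H$ is supported on $\overline{Ge}$. If $g^{-1}e\in\g_{\geq2}$, then
$g$ lies in the Jacobson--Morozov parabolic subgroup of $e$. Hence the stalk of
$J_H$ at $e$ equals that of $I_{\fb'}$, as a representation of
$\pi_0Z_G(e)=\pi_0Z_{G_0}(e)$.

Let $\phi$ be an irreducible representation that occurs in $H^*(\BB_e)$. By Lemma
\ref{l:graded}, some linear combination of the classes $[J_H]$ is supported on
$\overline{Ge}$ and has stalk $\phi$ at $e$. As $(e,\phi)$ varies, these
combinations are linearly independent, by triangularity. By the Springer
correspondence, there are at least $|\operatorname{Irr}W|$ such pairs.

Thus $\mathbf D^\top\mathbf D$ is positive definite at $qt=1$, so its determinant is
a nonzero polynomial. The formula for $\chi_w$ now follows from \eqref{e:main}.\qed

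\section{Minuscule weights}\label{s:min}

\subsection{The recursion}
For $J\subset S$, let $P_J\supset B$, $M_J$ and $W_J$ be the corresponding parabolic
subgroup, Levi subgroup and Weyl group. Let $\OO_J=\RR_{M_J}^{W_J}$ be the coordinate
ring of the commuting scheme of $M_J$. For a $P_J$-module $U$, put
\[
Y_J(U)=\Eis_{P_J}(\OO_J;U).
\]
For a weight $\nu$, let $J(\nu)$ be the set of simple roots orthogonal to $\nu$. We
call a dominant weight $\la$ \emph{minuscule} if $\langle\la,\al^\vee\rangle\le1$ for
all $\al\in R_+$. The simple module $V_\la$ has $\C_\la$ as a $P_{J(\la)}$-quotient.
This quotient map induces the map in the following theorem.

\begin{thm}\label{t:min}
If $\la$ is minuscule, then $V_\la\otimes\C[\fC]\to Y_{J(\la)}(\C_\la)$ is an
isomorphism in the derived category.
\end{thm}

For the vector representation of $GL_n$, the resulting identity of characters is the
recursion of Garbali and Zinn-Justin \cite[Theorems 2 and 3]{GZ}.

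Suppose that $J$ has no component of type $G_2$, $F_4$ or $E_8$. Then we can choose
a chain $J=J_0\supset J_1\supset\dots\supset J_k=\emptyset$ and weights $\la_i$,
minuscule for $M_{J_{i-1}}$, such that $J_i=J_{i-1}\cap J(\la_i)$. Put
\[
\phi_J=\prod_{i=1}^k\frac{e^{\la_i}}{\sum_{\mu\in W_{J_{i-1}}\la_i}e^\mu}.
\]
Applying Theorem \ref{t:min} repeatedly, and using \eqref{e:cheis} and
\eqref{e:inv}, we obtain a closed formula.

\begin{cor}\label{c:closed}
We have $\ch\RR^{W_J}=\Sigma(\phi_J)$. In particular, $\ch\C[\fC]=\Sigma(\phi_S)$ in
types $A$, $B$, $C$, $D$, $E_6$ and $E_7$.
\end{cor}

\begin{examp}
In the standard coordinates, one may take for $\phi_S$:
\[
\begin{array}{llll}
\mathfrak{gl}_n:&\displaystyle\prod_{k=1}^n\frac{z_k}{\sum_{j\ge k}z_j},\qquad&
\mathfrak{so}_{2n+1}:&\displaystyle\prod_{k=1}^n\frac{z_k}{1+z_k}\cdot
\frac{z_k}{\sum_{j\ge k}z_j},\\[16pt]
\mathfrak{sp}_{2n}:&\displaystyle\prod_{k=1}^n\frac{z_k}{\sum_{j\ge k}(z_j+z_j^{-1})},\qquad&
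\mathfrak{so}_{2n}:&\displaystyle\prod_{k=1}^{n-1}\frac{z_k}{\sum_{j\ge k}(z_j+z_j^{-1})}.
\end{array}
\]
For $E_7$ and $E_6$, use the chain $E_7\supset E_6\supset D_5$ and the modules of
dimensions $56$ and $27$.

For $GL_n$, the Frobenius character of $\RR$ is
$\sum_{\kappa\vdash n}\Sigma(\phi_\kappa)\,m_\kappa$. Here $m_\kappa$ is the monomial
symmetric function, and $\phi_\kappa$ is the product of the expressions for
$\mathfrak{gl}_{\kappa_i}$ over consecutive blocks of variables. This removes the
restriction on highest weights in \cite[\S5.3]{BG}. Such sums belong to the
commutative shuffle algebra of \cite{FHHSY}.
\end{examp}

We prove Theorem \ref{t:min} in the rest of this section. The idea is to confine
the cone of the map to two disjoint ranges of cohomological degrees.

\subsection{Vanishing}

\begin{lem}\label{l:van}
Let $\la$ be dominant. Then $\EE(\la)\in D^{\le0}$ and $\EE(-\la)\in D^{\ge0}$.
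Moreover, $H^0\EE(-\la)$ is torsion free.
\end{lem}

\begin{proof}
Let $n=\dim\tg$, and let $\LL_\la$ be the line bundle induced from $\C_\la$. The
complex $\EE(\la)$ is a module over the ring $\C[\g\times\ft]$ of functions of $y$
and of its image in $\fb/\fn$. Tensor it with the Koszul resolution of $\C$ over
this ring. On $\tg$, the result is $\LL_\la$ tensored with the Koszul complex of the
surjection of vector bundles $\fn^*\oplus\g^*\oplus\ft^*\to\fb^*$. The kernel of this
surjection is the tangent bundle of $\tg$, because $\fb^*$ is the normal bundle of
$\tg$ in $G/B\times\g\times\ft$. Since $\omega_{\tg}$ is trivial,
\[
\EE(\la)\otimes^L_{\C[\g\times\ft]}\C\simeq
\bigoplus_kR\Gamma(\tg,\Omega^{n-k}\otimes\LL_\la)[k].
\]

The bundle $\LL_\la$ descends to an ample bundle on $G/P$, where $P=P_{J(\la)}$. The
map $\tg\to G/P\times\g$ is small onto its image, so the direct image of
$\omega_{\tg}$ is a single Hodge module $\NN$. The right hand side above is
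$R\Gamma(\gr\DR\NN\otimes\LL_\la)$. Extend $\NN$ to $G/P\times\mathbb P$, where
$\mathbb P$ is the projective completion of $\g$. Saito's vanishing theorem
\cite[2.33]{Sa2} says that $\gr\DR\NN$, twisted by an ample line bundle, has no
hypercohomology in positive degrees. Apply it to $\LL_\la\boxtimes\OO(m)$ with
$m\gg0$. It follows that $\gr\DR\NN\otimes\LL_\la$ has no higher direct images on
$\mathbb P$, and in particular none on $\g$. The graded Nakayama lemma now gives
$\EE(\la)\in D^{\le0}$.

The map $G\times_B(\fb\times\fb)\to\g\times\g$ has relative dualizing complex
$\det\fn^*[-N]$. The dual of the Koszul complex $\wedge\fn^*$ is
$\wedge\fn^*\otimes\det\fn[-N]$. So, up to a shift of bidegree, Grothendieck duality
gives
\[
\EE(-\la)\simeq R\operatorname{Hom}_{\C[\g\times\g]}(\EE(\la),\C[\g\times\g])[2N].
\]
The cohomology of $\EE(\la)$ is supported on $\fC$, which has codimension $2N$.
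Hence $\EE(-\la)\in D^{\ge0}$, and
$H^0\EE(-\la)=\operatorname{Ext}^{2N}(H^0\EE(\la),\C[\g\times\g])$. This module has no
associated prime of height greater than $2N$.
\end{proof}

\subsection{A cube of complexes}
Let $J\subset J'$. By \eqref{e:inv}, inducing $\OO_J$ to $M_{J'}$ gives
$\RR_{M_{J'}}^{W_J}$, which contains $\OO_{J'}$. Let $U'$ be a $P_{J'}$-module and $U$
a $P_J$-module. By \eqref{e:trans}, each $P_J$-linear map $U'\to U$ induces a map
\[
Y_{J'}(U')\to Y_J(U).
\]

We need these maps to form a homotopy coherent diagram. We work in derived
$\infty$-categories, where the transitivity and base change isomorphisms are
coherent. It is then enough to check coherence at the level of the Levi subgroups.
There, all the objects induced from the rings $\OO_J$ are concentrated in degree
zero, so the mapping spaces between them are discrete. Coherence thus reduces to the
compatibility of the inclusions
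$\RR_M^{W_{J''}}\subset\RR_M^{W_{J'}}\subset\RR_M^{W_J}$, which is clear.

Consequently, a compatible family $(U_J)_{J\subset S}$ of $P_J$-modules has a total
complex $\operatorname{Tot}Y_J(U_J)$, in which the term indexed by $J$ is shifted by
$[\,|J|\,]$. This construction is exact in the family.

We also recall a consequence of the fact that the Coxeter complex is a sphere
\cite{So}. For any $W$-module $E$, the inclusions give
\begin{equation}\label{e:solomon}
\operatorname{Tot}_{J\subset S}E^{W_J}\simeq E^{\sgn},
\end{equation}
where the sign component $E^{\sgn}$ sits in degree zero.

\subsection{Proof of Theorem \ref{t:min}}
We use induction on $s=|S|$. If $\la$ is orthogonal to all roots, there is nothing
to prove, so assume that it is not. Put $V=V_\la$, and let $C$ be the cone of
$Y_S(V)\to Y_{J(\la)}(\C_\la)$. The target is a summand of $\EE(\la)$, by
\eqref{e:trans}. So Lemma \ref{l:van} gives $C\in D^{\le0}$. Also, $C$ vanishes over
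$\fC^\circ$, because the weights of $V$ form a single $W$-orbit and have multiplicity
one.

For $\nu\in W\la$ dominant for $M_J$, let $V_{J,\nu}$ be the simple $M_J$-module of
highest weight $\nu$. Apply $\Eis_{P_J}$ to the induction hypothesis for $M_J$. We get
\begin{equation}\label{e:hyp}
Y_J(V_{J,\nu})\xrightarrow{\ \sim\ }Y_{J\cap J(\nu)}(\C_\nu)\qquad\text{for }J\ne S.
\end{equation}

Let $Z=\operatorname{Tot}Y_J(V)$. Since $Y_J(V)=V\otimes\RR^{W_J}$, formula
\eqref{e:solomon} gives $Z\simeq V\otimes\RR^{\sgn}$, in degree zero.

We now filter $Z$. List the weights of $V$ as $\nu_1=w_0\la,\nu_2,\dots,\nu_m=\la$,
in an order that refines the dominance order. The span $V_k$ of the first $k$ weight
spaces is $B$-stable. Put $V_k^J=\bigcap_{w\in W_J}wV_k$. This subspace is
$P_J$-stable, and $V_k^{J'}\subset V_k^J$ for $J\subset J'$. The quotient
$V^J_k/V^J_{k-1}$ is $V_{J,\nu_k}$ if $\nu_k$ is dominant for $M_J$, and it is zero
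otherwise. Hence $Z$ has a filtration with successive quotients
\[
Z_\nu=\operatorname{Tot}_{J\subset S(\nu)}Y_J(V_{J,\nu}),\qquad
S(\nu)=\{\al\in S:\langle\nu,\al^\vee\rangle\ge0\},
\]
for $\nu=\nu_1,\dots,\nu_m$. There are three cases.

\emph{(a) $\nu\neq\la,\,w_0\la$.} Then $S(\nu)\ne S$, and some $\al\in S$ has
$\langle\nu,\al^\vee\rangle=1$. By \eqref{e:hyp}, every edge
$Y_{J\cup\al}(V_{J\cup\al,\nu})\to Y_J(V_{J,\nu})$ of the cube is an isomorphism. So
$Z_\nu=0$.

\emph{(b) $\nu=\la$.} Choose $\al\in S$ with $\langle\la,\al^\vee\rangle=1$. By
\eqref{e:hyp}, all edges in the direction $\al$ are isomorphisms, except possibly the
edge with $J=S\setminus\al$. The cone of that edge is $C$, again by \eqref{e:hyp}. So
$Z_\la\simeq C[s-1]$.

\emph{(c) $\nu=w_0\la$.} Then $S(\nu)=J(\nu)$, and each $V_{J,\nu}$ is $\C_\nu$. Let
$P=P_{J(\nu)}$, with Levi subgroup $M$. By \eqref{e:inv} and \eqref{e:solomon} for
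$M$, we have $Z_\nu\simeq\Eis_P(\RR_M^{\sgn};\C_\nu)$. This is a summand of
$\EE(w_0\la)$. By Lemma \ref{l:van}, it lies in $D^{\ge0}$ and its $H^0$ is torsion
free.

We obtain an exact triangle
\[
Z_{w_0\la}\longrightarrow V\otimes\RR^{\sgn}\longrightarrow C[s-1].
\]
It shows that $C[s-1]\in D^{\ge-1}$, and that $H^{-1}(C[s-1])$ is a submodule of
$H^0Z_{w_0\la}$. This submodule is torsion free and vanishes over $\fC^\circ$, so it
is zero. Thus $C[s-1]\in D^{\ge0}$. We also know that $C[s-1]\in D^{\le1-s}$. If
$s\ge2$, it follows that $C=0$.

If $s=1$, then $C$ is concentrated in degree zero, and it suffices to show that
$\ch C=0$. Let $\al$ be the simple root and put $a=e^\al$. The ideal of $\fC$ is
generated by the maximal minors of a generic $3\times2$ matrix. Its Hilbert--Burch
resolution gives
\[
\Delta(q)\Delta(t)\ch\C[\fC]=1+qt(q+t)-qt\,(a+1+a^{-1}).
\]
By \eqref{e:cheis}, $\Delta(q)\Delta(t)\ch\EE(\la)$ is the Weyl symmetrization of
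\[
e^\la(1-qta)(1-qa^{-1})(1-ta^{-1})
=e^\la\big(-qta+1+qt(q+t)-(q+t+q^2t^2)a^{-1}+qta^{-2}\big).
\]
The weights $\la-\al$ and $\la-2\al$ contribute $0$ and $-\ch V_\la$, respectively.
So the symmetrization equals
\[
\big(1+qt(q+t)\big)\ch V_\la-qt\,(\ch V_{\la+\al}+\ch V_\la).
\]
By the Clebsch--Gordan rule, this is $\Delta(q)\Delta(t)\ch(V_\la\otimes\C[\fC])$.\qed

\section{Rank at most four}\label{s:small}

\subsection{Interpolation}
Types $G_2$ and $F_4$ have no nonzero minuscule weight, so we argue differently. Put
\[
p(u)=\frac1{|W|}\sum_{w\in W}\det(u-w)\,\chi_w .
\]
This is a polynomial of degree $r$ in $u$. By Theorem \ref{t:koszul}, its leading
coefficient is $\ch\C[\fC]$. Write $W_J(u)=\sum_{w\in W_J}u^{\ell(w)}$, and let
$\mathfrak p_J$ be the Lie algebra of $P_J$.

\begin{thm}\label{t:small}
For every $G$ we have
\[
p\Big(\frac1{qt}\Big)=\frac{\Delta(qt)}{(qt)^r\Delta(q)\Delta(t)},\qquad
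p(t)=\frac{(-1)^rq^N}{\Delta(q)},\qquad
p\Big(\frac1t\Big)=t^{-r}\sum_{J\subset S}\frac{(-1)^{|J|}F_{\mathfrak p_J}}{W_J(qt)}.
\]
Exchanging $q$ and $t$ gives $p(q)$ and $p(1/q)$. If $r\le4$, and $\Lambda$ is any
set of $r+1$ elements of $\{q,t,q^{-1},t^{-1},(qt)^{-1}\}$, then
\[
\ch\C[\fC]=\sum_{u\in\Lambda}\frac{p(u)}{\prod_{u'\in\Lambda\setminus u}(u-u')}.
\]
\end{thm}

\begin{proof}
We have $\ch K_G=\Delta(qt)/\Delta(q)\Delta(t)$. By Theorem \ref{t:koszul}, this
equals $(qt)^rp(1/qt)$, which gives the first value.

For $H=\mathfrak p_J$, a regular semisimple fibre of $\mu_H$ is a disjoint union of
$|W/W_J|$ copies of $P_J/B$, and $D_H=W_J(u)\Ind_{W_J}^W1$. For $J=S$, Macdonald's
identity
\[
\sum_{v\in W} v\prod_{\al\in R_+}\frac{1-ue^\al}{1-e^\al}=W_S(u)
\]
gives $F_\g=q^NW_S(qt)/\Delta(q)$. So \eqref{e:main} yields the second value.

The third value follows from \eqref{e:main} and the two identities
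\[
\sum_J(-1)^{|J|}\Ind_{W_J}^W1=\sgn,\qquad \sgn(w)\det(w-t)=\det(1-tw).
\]
The involution $(x,y)\mapsto(y,x)$ commutes with $G\times W$, so each $\chi_w$ is
symmetric in $q$ and $t$. The last formula is Lagrange interpolation.
\end{proof}

\begin{examp}
For $r=2$, take $\Lambda=\{q,t,(qt)^{-1}\}$. Then
\[
\Delta(q)\Delta(t)\ch\C[\fC]=\frac{\Delta(qt)}{(1-q^2t)(1-qt^2)}
+\frac{qt}{q-t}\left(\frac{q^N\Delta(t)}{1-qt^2}-\frac{t^N\Delta(q)}{1-q^2t}\right).
\]
In type $G_2$, put $e^\al=1$ and let $q\to t$. The Hilbert series becomes
$h(t)/(1-t)^{16}$, where
\begin{align*}
h(t)&=\frac{(1+t)^{14}+t^7(6+14t+14t^2+7t^3)}{(1+t+t^2)^2}\\
&=1+12t+64t^2+198t^3+388t^4+492t^5+395t^6+198t^7+64t^8+12t^9+t^{10}.
\end{align*}
This agrees with the series computed independently in \cite[Theorem 1.1]{Go}.
\end{examp}

The commuting scheme of a direct sum is the product of the commuting schemes of the
summands. So Corollary \ref{c:closed} and Theorem \ref{t:small} together give a
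closed formula for $\ch\C[\fC]$ whenever $\g$ has no factor of type $E_8$.

\end{document}
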